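\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lemmaA}{Lemma}[section]
\newtheorem{propA}[lemmaA]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\ocM}{\overline{\mathcal M}}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\begin{document}

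\title[The order of growth in the Shafarevich problem]{The Order of Growth in the Shafarevich Problem for Canonically Polarized Manifolds and Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the smooth families of canonically polarized manifolds with given Hilbert polynomial over a curve of genus $q$ with $s$ punctures fall into at most $c^{q+s+1}$ deformation types, where $c$ depends only on the Hilbert polynomial. This order of growth is optimal in every fibre dimension. The same bound holds for maps to a quasi-projective moduli stack with quasi-finite period map. For principally polarized abelian varieties we extend it to bases of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}

We work over $\bC$. A curve of \textbf{\emph{type $(q,s)$}} is a complement $U=C-S$, where $C$ is a smooth connected projective curve of genus $q$ and $S$ is a set of $s$ points.

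A.\ Parshin \cite{par} and S.\ Arakelov \cite{ara} proved the conjecture of Shafarevich that $U$ carries only finitely many non-isotrivial smooth families of curves of a given genus $g\ge 2$. L.\ Caporaso \cite{cap} bounded their number in terms of $(g,q,s)$ alone, and G.\ Heier \cite{heier1} made such a bound effective.

Families with higher-dimensional fibres need not be rigid, and so one counts deformation types, the base being kept fixed. Finiteness is due to G.\ Faltings \cite{fal} for principally polarized abelian varieties. For canonically polarized manifolds it is due to S.\ Kov\'acs and M.\ Lieblich \cite{KL}, who built on degree bounds of E.\ Bedulev, E.\ Viehweg and K.\ Zuo \cite{BV,VZ} and who also proved uniformity in the base. See \cite{shentu} for recent work on boundedness for more general polarized families. In Hodge theory one has P.\ Deligne's finiteness theorem for monodromy representations \cite{del}, and the theorem of A.\ Javanpeykar and D.\ Litt \cite{JL} that a pointed curve has only finitely many pointed maps to a variety with a quasi-finite period map.

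These results leave open how fast the number of deformation types can grow with the topology of the base. The best estimate known to us in arbitrary fibre dimension is Heier's \cite{heier2}. Like \cite{heier1} and the earlier work of L.\ Guerra \cite{guerra}, it counts components of Chow varieties. The bounds obtained in that way grow faster than any exponential in $q+s$, whereas twisting by automorphisms produces only exponentially many families. We show that the exponential order is the true one.

\subsection{Main result}

Let $\cM$ be a stack. A \textbf{\emph{family of maps}} from $U$ to $\cM$ is a morphism $U\times T\to\cM$ with $T$ an irreducible variety. A set of maps is \textbf{\emph{covered by $k$ families}} if there are at most $k$ families such that every map in the set is isomorphic to a member of one of them. Such a set meets at most $k$ deformation types.

The main result holds for every quasi-projective stack $\cM$ (see Section~\ref{ssec:stacks}). The degree of a map is measured by a fixed ample line bundle on a compactification of the coarse moduli space.

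\begin{thm*}[=Theorem~\ref{thm:main}]
There is a constant $c$, depending only on $\cM$ and the line bundle, such that for every curve $U$ of type $(q,s)$ and every integer $d\ge0$, the maps $U\to\cM$ of degree at most $d$ are covered by $c^{d+q+s+1}$ families.
\end{thm*}

If $\cM$ is an affine variety, a map to it is a tuple of functions with bounded poles. These depend on $O(d+1)$ parameters, subject to equations whose degrees depend only on $\cM$, and B\'ezout's inequality gives the result. We reduce to this situation by means of an equivariant form of J.-P.\ Jouanolou's device \cite{jou}. We construct one affine scheme $J$ over $\cM$ to which every map from an affine curve lifts. The essential point is that the lift can be chosen with polar divisor of degree \emph{linear} in $d+q+s+1$.

\subsection{Geometric applications}

\begin{thm*}[=Theorem~\ref{thm:can}, Proposition~\ref{prop:sharp}]
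For every polynomial $h$ there is a constant $c_h$ such that, over any curve of type $(q,s)$, the smooth families of canonically polarized manifolds with Hilbert polynomial $h$ form at most $c_h^{\,q+s+1}$ deformation types.

For $h(m)=(2m-1)^n$ and all $n\ge1$, $q\ge 0$, $s\ge3$, some curve of type $(q,s)$ carries at least $2^{2q+s-5}$ deformation types of non-isotrivial families.
\end{thm*}

In particular the upper bound applies to the number of rigid families. It also holds for stacks with a quasi-finite period map. For varieties with such a period map it bounds the actual number of pointed maps, uniformly in the curve and in the two base points (Theorem~\ref{thm:period}). For abelian varieties, the flatness of deformations of period maps \cite{fal,peters} allows us to treat any base.

\begin{thm*}[=Theorem~\ref{thm:ab}]
Let $B$ be a smooth connected quasi-projective variety, and let $U\to B$ be a map from a curve of type $(q,s)$ which is surjective on fundamental groups. Then the principally polarized abelian schemes of relative dimension $g$ over $B$ form at most $c_g^{\,q+s+1}$ deformation types, where $c_g$ depends only on $g$.
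\end{thm*}

\begin{rmk}
Our bounds are optimal in their dependence on $q$ and $s$, but we do not compute the constants $c_h$ and $c_g$. We treat canonically polarized families over curves only. The method needs an algebraic target, so it does not count all integral variations of Hodge structure of a given rank.
\end{rmk}

\subsection{Structure of the paper}

Section~\ref{sec:affine} treats the affine case, in the form needed later. In Section~\ref{sec:bundles} we split exact sequences of vector bundles on a curve, with control on the poles. The scheme $J$ and the lifts to it are constructed in Section~\ref{sec:models}. The main theorem is proved in Section~\ref{sec:count} and applied in Section~\ref{sec:appl}. In Appendix~\ref{sec:arakelov} we put the known Arakelov inequalities in the form in which we use them.

\section{The affine case}\label{sec:affine}

\subsection{Solutions with bounded poles}

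We use B\'ezout's inequality in the following form \cite{heintz}: a subset of $\bA^k$ defined by any number of polynomials of degree at most $e$, where $e\ge1$, has at most $e^k$ irreducible components.

\begin{lemma}\label{lem:bezout}
Let $R\subset\bA^m$ be defined by polynomials of degree at most $e$. Let $D$ be an effective divisor of degree $\delta$ on $C$, and let $H_1,\dots,H_m$ be linear subspaces of $H^0(C,\cO(D))$. Then the set
\[
T=\{\varphi\in H_1\times\dots\times H_m \mid \varphi \text{ is a $\bC(C)$-point of } R\}
\]
is algebraic and has at most $e^{m(\delta+1)}$ irreducible components. The same bound holds for any subset of $T$ defined by further equations of degree at most $e$.
\end{lemma}

\begin{proof}
The vector space $H_1\times\dots\times H_m$ has dimension at most $m(\delta+1)$. If $P$ is one of the equations of $R$, then $\varphi\mapsto P(\varphi)$ is a polynomial map of degree at most $e$ from this space to $H^0(C,\cO(eD))$. The set $T$ is the common zero set of the coordinates of these maps.
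\end{proof}

The number of equations of $T$ depends on $C$ and $D$, but it plays no role in the bound.

\section{Splittings with bounded poles}\label{sec:bundles}

\subsection{Bounded vector bundles}

Let $b\ge0$ be an integer. We call a vector bundle on $C$ \textbf{\emph{$b$-bounded}} if its Harder--Narasimhan slopes lie in $[-b,b]$.

For a bundle $E$ of rank $r$ and a finite-dimensional representation $W$ of $\GL_r$, we write $W(E)$ for the associated bundle. There is an integer $a$ such that
\begin{equation}\label{eq:rep}
W(E)\ \text{ is a direct summand of a sum of bundles }\ E^{\otimes i}\otimes (E^\vee)^{\otimes j},\quad i+j\le a,
\end{equation}
functorially in $E$. Tensor products of semistable bundles are semistable in characteristic zero. So $W(E)$ is $ab$-bounded if $E$ is $b$-bounded.

Fix a point $p\in C$.

\begin{lemma}\label{lem:split}
Let $0\to F'\to F\to F''\to0$ be an exact sequence of vector bundles with $F'$ and $F''$ $b$-bounded. For $m\ge 2b+2q$, the inclusion $F''\to F''(mp)$ lifts to a map $F''\to F(mp)$.
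\end{lemma}

\begin{proof}
The obstruction lies in $H^1(C,F''^\vee\otimes F'(mp))$, which is dual to $\Hom(F'(mp),F''\otimes K_C)$. The slopes of $F'(mp)$ are at least $m-b$, and those of $F''\otimes K_C$ are at most $b+2q-2<m-b$. So this group vanishes.
\end{proof}

\subsection{Two consequences}

\begin{lemma}\label{lem:unimodular}
Let $F$ be a $b$-bounded bundle of rank $k$, and let $y$ be a non-zero section with divisor of zeros $Y$. Then $\deg Y\le b$, and for $m\ge 4kb+2q$ there is a section $\xi$ of $F^\vee(Y+mp)$ with $\langle\xi,y\rangle=1$.
\end{lemma}

\begin{proof}
The section $y$ generates a subbundle $\cO(Y)\subset F$, so $0\le\deg Y\le b$. Dualizing gives
\[
0\to F'\to F^\vee\xrightarrow{\ y\ }\cO(-Y)\to0 .
\]
The slopes of $F'$ are at most $b$, and $\deg F'\ge -kb$. Every quotient of $F'$ therefore has degree at least $-2kb$, so $F'$ is $2kb$-bounded. Lemma~\ref{lem:split} gives a map $\cO(-Y)\to F^\vee(mp)$, and this is the required $\xi$.
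\end{proof}

\begin{lemma}\label{lem:summand}
Let $E$ be a $b$-bounded bundle of rank $r$. For $m\ge 4r(b+q)+2q$ there are maps
\[
\alpha:E\to\cO(mp)^{r+1},\qquad \beta:\cO^{r+1}\to E(mp)
\]
with $\beta\alpha=\mathrm{id}_E$ on $C-\{p\}$.
\end{lemma}

\begin{proof}
Put $k=b+2q$. The slopes of $E(kp)$ lie in $[2q,2b+2q]$, so $E(kp)$ is globally generated. Since $C$ is a curve, $r+1$ general sections generate it. They define a surjection $\beta:\cO^{r+1}\to E(kp)$ with kernel $(\det E(kp))^{-1}$. Both the kernel and $E(kp)$ are $2r(b+q)$-bounded. Lemma~\ref{lem:split} provides a map $E(kp)\to\cO(mp)^{r+1}$, and we let $\alpha$ be its restriction to $E$. Finally, note that $k\le m$.
\end{proof}

\section{Affine models of quasi-projective stacks}\label{sec:models}

\subsection{Basics on quasi-projective stacks}\label{ssec:stacks}

Following A.\ Kresch, we call a separated Deligne--Mumford stack $\cM$ of finite type \textbf{\emph{quasi-projective}} if it is the quotient of an algebraic space by a linear algebraic group and its coarse moduli space $M$ is quasi-projective. We only map reduced schemes to $\cM$, so we may assume that $\cM$ is reduced. We use the following facts.

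\begin{enumerate}
\item $\cM$ is an open substack of a proper Deligne--Mumford quotient stack $\ocM$ with projective coarse moduli space $\oM$ \cite[\S5]{kresch}.
\item $\ocM$ carries a vector bundle $\cE_0$ on whose fibres all stabilizer groups act faithfully. The frame bundle of any bundle with this property is an algebraic space \cite[Lemma~2.12]{EHKV}.
\item There is a finite surjective morphism $N\to\ocM$ from a scheme \cite[Theorem~2.7]{EHKV}. This scheme is finite over $\oM$, and hence projective.
\end{enumerate}

Fix an ample line bundle $L$ on $\oM$, and denote its pull-backs by the same letter. A map $f:U\to\cM$ induces a morphism $C\to\oM$. The \textbf{\emph{degree}} $\deg f$ is the degree of $L$ on $C$.

\begin{lemma}\label{lem:compare}
Let $\deg'$ be the degree defined by another projective compactification of $M$ and an ample line bundle on it. There is a constant $b$ with $\deg f\le b\deg'f$ for all $U$ and $f$.
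\end{lemma}

\begin{proof}
We may assume that both bundles are very ample. Cover $M$ by finitely many open sets on each of which the first embedding is given by forms of one degree in the coordinates of the second. Let $b$ be the largest of these degrees. The generic point of $U$ maps to one of the open sets, and the inequality follows.
\end{proof}

\subsection{Construction of the model}\label{ssec:J}

Put $\cE=\cE_0\oplus L$. Let $r$ be its rank, put $G=\GL_r$, and let $Z$ be the frame bundle of $\cE$, so that $\ocM=[Z/G]$. The next lemma is of a well-known kind; compare \cite{totaro}.

\begin{lemma}
$Z$ is a quasi-affine scheme.
\end{lemma}

\begin{proof}
The scheme $Z\times_{\ocM}N$ is affine over $N$, and hence over $\oM$. It is also finite and surjective over the separated algebraic space $Z$. By Chevalley's theorem \cite[III.4.1]{knutson}, the morphism $Z\to\oM$ is affine. Thus $Z$ is a scheme and $L$ is ample on it. On $Z$ the bundle $L^{-1}$ is a direct summand of the trivial bundle $\cE^\vee$, so it is globally generated. Therefore $\cO_Z=L\otimes L^{-1}$ is ample.
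\end{proof}

Choose a $G$-equivariant locally closed embedding $w:Z\to W$ in a finite-dimensional representation. Let $Z^\circ\subset Z$ be the inverse image of $\cM$, and let $X$ be its closure in $W$. The set $X-Z^\circ$ is closed and $G$-stable. It is therefore the zero set of an equivariant polynomial map $y:W\to V$ to another representation. We may regard $w$ and $y\circ w$ as global sections of $W(\cE)$ and $V(\cE)$ on $\ocM$, and we denote these by $w$ and $y$.

Consider the affine $G$-schemes
\begin{align*}
Z'&=\{(x,\xi)\in X\times V^\vee \mid \langle\xi,y(x)\rangle=1\},\\
P&=\{(\alpha,\beta)\in\Hom(\bC^r,\bC^{r+1})\times\Hom(\bC^{r+1},\bC^r)\mid \beta\alpha=\mathrm{id}\},
\end{align*}
where $G$ acts trivially on $\bC^{r+1}$. The first projection maps $Z'$ to $Z^\circ$. The map $(\alpha,\beta)\mapsto\alpha\beta$ makes $P$ a principal $G$-bundle over the affine variety of idempotents of rank $r$ in $\End(\bC^{r+1})$. So the associated bundle
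\[
J=(Z'\times P)/G
\]
is an affine scheme of finite type, and $Z'\times P\to J$ is a principal $G$-bundle. Together with the equivariant map $Z'\times P\to Z^\circ$, this bundle defines a morphism
\[
\rho:J\longrightarrow[Z^\circ/G]=\cM .
\]

We fix generators $z_1,\dots,z_\ell$ of $\bC[J]=\bC[Z'\times P]^G$. Since $G$ is reductive, they are restrictions of invariant polynomials in $(x,\xi,\alpha,\beta)$. From now on a \emph{constant} is a positive integer depending only on the choices made so far, and not on the curve or the map.

\subsection{Lifting maps to the model}

We first extend the pull-back of $\cE$ across the punctures.

\begin{lemma}\label{lem:extend}
There is a constant $a$ with the following property. For every $f:U\to\cM$ of degree at most $d$, the bundle $f^*\cE$ extends to an $(ad+s)$-bounded bundle $E$ on $C$ such that
\[
f^*w\in H^0(C,W(E)(aS)),\qquad f^*y\in H^0(C,V(E)(aS)).
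\]
\end{lemma}

\begin{proof}
Choose $a$ such that \eqref{eq:rep} holds for $W$ and $V$, and such that $\cE\otimes L^a$ and $\cE^\vee\otimes L^a$ become globally generated on $N$.

There is a finite Galois cover $\pi:C'\to C$, with group $\Gamma$, such that $f\circ\pi$ lifts to $N$ at the generic point. The lift extends to $C'$ and gives a map $f':C'\to\ocM$. The diagonal of $\ocM$ is finite. So an isomorphism between two maps from a smooth curve to $\ocM$, given at the generic point, extends uniquely to the whole curve. It follows that $f'\simeq f\circ\pi$ over $\pi^{-1}(U)$. It also follows that the natural action of $\Gamma$ on $\pi^*f^*\cE$ extends to $E'=f'^*\cE$.

Put $E=(\pi_*E')^\Gamma$. This bundle extends $f^*\cE$. At a point of $C'$ with ramification index $e$, choose a local parameter $u$ and a local frame $v_1,\dots,v_r$ of $E'$ consisting of eigenvectors for the cyclic stabilizer. After completion, $E$ has a frame $u^{k_i}v_i$ with $0\le k_i<e$. Over $U$ we have $E'=\pi^*E$. Hence
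\begin{equation}\label{eq:sandwich}
\pi^*E\subset E'\subset\pi^*(E(S)).
\end{equation}

By the choice of $a$, the bundle $E'$ is $ad|\Gamma|$-bounded. The first inclusion in \eqref{eq:sandwich} shows that every subbundle of $E$ has slope at most $ad$. If $Q$ is a quotient bundle of $E$, the second inclusion gives a generically surjective map $E'\to\pi^*(Q(S))$. So $Q$ has slope at least $-ad-s$.

Finally, \eqref{eq:sandwich} gives $E'^\vee\subset\pi^*E^\vee$. Together with \eqref{eq:rep}, this yields $W(E')\subset\pi^*(W(E)(aS))$, and likewise for $V$. The sections $f'^*w$ and $f'^*y$ are regular on $C'$, which proves the last assertion.
\end{proof}

\begin{prop}\label{prop:lift}
There is a constant $a_1$ with the following property. Let $f:U\to\cM$ have degree at most $d$, and let $p\in U$. Then there are a morphism $\tilde f:U-\{p\}\to J$ and an effective divisor $D$ supported on $S\cup\{p\}$ such that $\rho\circ\tilde f\simeq f|_{U-\{p\}}$ and
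\[
\deg D\le a_1(d+q+s+1),\qquad z_i\circ\tilde f\in H^0(C,\cO(D))\quad(1\le i\le\ell).
\]
\end{prop}

\begin{proof}
Write $\kappa=d+q+s+1$, and take $E$ as in Lemma~\ref{lem:extend}. The bundles $E$ and $F=V(E)(aS)$ are $b$-bounded, with $b$ a constant multiple of $\kappa$. Since $f$ maps $U$ to $\cM$, the section $f^*y$ of $F$ has no zero on $U$. Its divisor of zeros $Y$ is thus supported on $S$.

Lemma~\ref{lem:unimodular} applied to $f^*y$ gives $\xi$, and Lemma~\ref{lem:summand} applied to $E$ gives $\alpha$ and $\beta$. We may use the same $m$ in both, and take it to be a constant multiple of $\kappa$. Note that $F^\vee\subset V^\vee(E)$. So $f^*w$, $\xi$, $\alpha$ and $\beta$ are meromorphic sections of bundles associated with $E$, with poles bounded by
\[
D_0=aS+Y+mp .
\]
The degree of $D_0$ is at most a constant multiple of $\kappa$.

On $U-\{p\}$ the four sections are regular and satisfy the equations of $Z'\times P$. They define an equivariant map from the frame bundle of $f^*\cE$ to $Z'\times P$, and hence a morphism $\tilde f:U-\{p\}\to J$. The composition of the equivariant map with the projection to $Z^\circ$ is the map which defines $f$. So $\rho\circ\tilde f\simeq f$ on $U-\{p\}$.

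The function $z_i\circ\tilde f$ is the value of a fixed invariant polynomial on the four sections. If all these polynomials have degree at most $e_0$, we may take $D=e_0D_0$.
\end{proof}

\section{Counting maps}\label{sec:count}

\subsection{The main theorem}

\begin{thm}[Main Theorem]\label{thm:main}
Let $\cM$ be a quasi-projective stack. There is a constant $c$ such that the following holds for every curve $U$ of type $(q,s)$ and every integer $d\ge0$.
\begin{enumerate}
\item The maps $U\to\cM$ of degree at most $d$ are covered by $c^{d+q+s+1}$ families.
\item Suppose that $\cM=M$ is a variety, and let $u\in U$ and $x\in M$. Then the maps of degree at most $d$ sending $u$ to $x$ are covered by $c^{d+q+s+1}$ families, all of whose members send $u$ to $x$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Since $\cM$ has finite diagonal, $R=J\times_\cM J$ is a scheme finite over $J\times J$. Embed $R$ in $\bA^{2\ell+k}$ using the $2\ell$ coordinates of $J\times J$ and $k$ further functions. The latter satisfy fixed monic equations over $\bC[J\times J]$. Hence there is a constant $e_1$ with the following property: if the first $2\ell$ coordinates of a $\bC(C)$-point of $R$ have poles bounded by an effective divisor $D'$, then all its coordinates have poles bounded by $e_1D'$. Let $R$ be defined by equations of degree at most $e$.

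Choose distinct points $p_1,p_2\in U$, and put $U_i=U-\{p_i\}$. Set
\[
\delta=2e_1a_1(d+q+s+1).
\]
The number of effective divisors $D$ of degree $\delta$ supported on $S\cup\{p_1,p_2\}$ is
\[
\binom{\delta+s+1}{s+1}\le2^{\delta+s+1}.
\]
For each such $D$, put $H=H^0(C,\cO(D))$, and let $H_i\subset H$ be the subspace of functions regular on $U_i$. Let
\[
T_D\subset H_1^\ell\times H_2^\ell\times H^k
\]
be the set of tuples which are $\bC(C)$-points of $R$. By Lemma~\ref{lem:bezout}, the sets $T_D$ together have at most
\begin{equation}\label{eq:count}
2^{\delta+s+1}\,e^{(2\ell+k)(\delta+1)}\le c^{d+q+s+1}
\end{equation}
irreducible components, for a suitable constant $c$.

Let $T$ be one of these components, with its reduced structure. Evaluation defines morphisms $U_i\times T\to J$ for $i=1,2$, and a morphism $(U_1\cap U_2)\times T\to R$ lying over them. By the definition of $R$, the latter is an isomorphism on the overlap between the two induced maps $U_i\times T\to\cM$. These maps therefore glue to a family $U\times T\to\cM$.

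It remains to see that every $f$ of degree at most $d$ occurs. Proposition~\ref{prop:lift} gives lifts $\tilde f_i:U_i\to J$ with poles bounded by divisors $D_i$. The isomorphisms $\rho\circ\tilde f_1\simeq f\simeq\rho\circ\tilde f_2$ define a morphism $U_1\cap U_2\to R$. Its coordinates have poles bounded by $e_1(D_1+D_2)$, a divisor of degree at most $\delta$. Enlarging this divisor to some $D$ as above, we obtain a point of $T_D$. The map glued from this point is isomorphic to $f$.

(2) Embed $M$ in some $\bP^m$. The graph of $\rho$ is closed in $\bA^\ell\times\bP^m$. After increasing $e$, we may therefore assume that every fibre $\rho^{-1}(x)$ is defined by equations of degree at most $e$. Choose $p_1\ne u$. Evaluation at $u$ is a linear form on $H_1$. So the condition $\tilde f_1(u)\in\rho^{-1}(x)$ imposes further equations of degree at most $e$ on $T_D$. By Lemma~\ref{lem:bezout} the bound \eqref{eq:count} still holds, and the rest of the proof is unchanged.
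\end{proof}

\begin{rmk}
If $s>0$, the families just constructed may contain maps of degree larger than $d$. This does not matter below, where all maps are counted. If $s=0$, the degree is constant in a family. So for any projective variety $M$, the scheme of maps $C\to M$ of degree $d$ has at most $c^{d+q+1}$ irreducible components.
\end{rmk}

\subsection{Stacks with an Arakelov inequality}

\begin{dfn}
A quasi-projective stack $\cM$ \textbf{\emph{satisfies an Arakelov inequality}} if there is a constant $a$ such that $\deg f\le a(q+s)$ for every curve $U$ of type $(q,s)$ and every $f:U\to\cM$.
\end{dfn}

By Lemma~\ref{lem:compare}, this property does not depend on the compactification or on $L$. Taking $d=a(q+s)$ in Theorem~\ref{thm:main}, we obtain the following.

\begin{corr}\label{cor:main}
If $\cM$ satisfies an Arakelov inequality, there is a constant $c$ such that, for every curve $U$ of type $(q,s)$, the set of all maps $U\to\cM$ is covered by $c^{q+s+1}$ families. If $\cM$ is a variety, the same holds for pointed maps and pointed families.
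\end{corr}

\section{Applications}\label{sec:appl}

\subsection{Canonically polarized manifolds}

\begin{thm}\label{thm:can}
For every polynomial $h$ there is a constant $c_h$ such that, over any curve of type $(q,s)$, the smooth families of canonically polarized manifolds with Hilbert polynomial $h$ are covered by $c_h^{\,q+s+1}$ families. This number thus bounds both the number of deformation types and the number of rigid families.
\end{thm}

\begin{proof}
The moduli stack $\cM_h$ of these manifolds is a separated Deligne--Mumford stack of finite type. It is the quotient of a locally closed subscheme of a Hilbert scheme by a projective linear group, and its coarse moduli space is quasi-projective \cite{viehweg}. By Proposition~\ref{prop:arcan} it satisfies an Arakelov inequality. Now apply Corollary~\ref{cor:main}.
\end{proof}

\subsection{Quasi-finite period maps}

We say that $\cM$ has a \textbf{\emph{quasi-finite period map}} if it carries a polarized integral variation of Hodge structure whose period map has finite fibres on $M$. Examples are the stack $\cA_g$ of principally polarized abelian varieties and the stacks of polarized K3 surfaces.

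We shall use the following consequence of the theorem of the fixed part \cite[\S7]{schmid}, \cite{del}. Consider a flat homomorphism between polarizable variations on a smooth connected quasi-projective variety. If it is a morphism of Hodge structures at one point, then it is one at every point.

\begin{thm}\label{thm:period}
Let $\cM$ be a quasi-projective stack with a quasi-finite period map. There is a constant $c$ such that the following holds for every curve $U$ of type $(q,s)$.
\begin{enumerate}
\item The maps $U\to\cM$ are covered by $c^{q+s+1}$ families.
\item If $\cM=M$ is a variety, then for all $u\in U$ and $x\in M$ there are at most $c^{q+s+1}$ morphisms $U\to M$ sending $u$ to $x$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:arhodge} and Corollary~\ref{cor:main}.

For (2), it now suffices to show that a family $F:U\times T\to M$ with $F(\{u\}\times T)=\{x\}$ is constant in $T$. After resolving singularities, we may assume that $T$ is smooth. The pulled-back variation is constant along $\{u\}\times T$. So $\pi_1(T)$ acts trivially, and the local system is pulled back from $U$. This gives a flat identification of the variations on any two curves $U\times\{t\}$ and $U\times\{t'\}$. It respects the Hodge structures at $u$, and hence everywhere. Thus the period map is constant on each $\{v\}\times T$. Since $T$ is connected and the period map is quasi-finite, $F$ is constant on each $\{v\}\times T$.
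\end{proof}

\subsection{Abelian schemes over a base of any dimension}

\begin{thm}\label{thm:ab}
For every $g$ there is a constant $c_g$ with the following property. Let $B$ be a smooth connected quasi-projective variety, and let $U\to B$ be a map from a curve of type $(q,s)$ such that $\pi_1(U)\to\pi_1(B)$ is onto. Then the maps $B\to\cA_g$ are covered by $c_g^{\,q+s+1}$ families $B\times T\to\cA_g$.
\end{thm}

\begin{proof}
Cover the maps $U\to\cA_g$ as in Theorem~\ref{thm:period}, with smooth quasi-projective parameter spaces. Let $U\times T\to\cA_g$ be one of these families, and let $\bV$ be the corresponding complex variation. Suppose that some member is the pull-back of a principally polarized abelian scheme $A$ over $B$. We claim that the whole family comes from $B\times T$.

We use Deligne's description \cite[1.12--1.13]{del} of a polarizable complex variation on a smooth quasi-projective variety. Its local system is semisimple. Each irreducible constituent underlies a polarizable complex variation. The given variation is the sum of these constituents, each tensored with a constant Hodge structure on its multiplicity space.

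Let $\bV_1,\dots,\bV_k$ be the distinct constituents of the variation of $A$ on $B$. Their pull-backs to $U$ remain irreducible and distinct. They are the constituents of $\bV|_{U\times\{t\}}$ for every $t$, since $T$ is connected. The multiplicity spaces
\[
\bW_{i,t}=\Hom_{\pi_1(U)}(\bV_i,\bV|_{U\times\{t\}})
\]
form a local system $\bW_i$ on $T$. For a fixed $u\in U$, it is a flat subbundle of $\Hom(\bV_{i,u},\bV|_{\{u\}\times T})$ whose fibres are Hodge substructures. So $\bW_i$ is a polarizable complex variation, and
\[
\bV'=\bigoplus_i\bV_i\boxtimes\bW_i
\]
is a polarizable complex variation on $B\times T$ whose pull-back to $U\times T$ is $\bV$.

The map $\pi_1(U\times T)\to\pi_1(B\times T)$ is onto. So the lattice, the real structure and the symplectic form of $\bV$ extend flatly to $\bV'$. The last two are compatible with the Hodge decomposition at one point, and hence everywhere. The resulting hermitian form is then non-degenerate on each Hodge summand. It has the correct sign at one point, and so at all points. Thus $\bV'$ is a principally polarized integral variation of type $(1,0)+(0,1)$. By A.\ Borel's theorem \cite{borel}, it defines an algebraic map $B\times T\to\cA_g$. This proves the claim.

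Now let $A'$ be a principally polarized abelian scheme over $B$ whose pull-back to $U$ is isomorphic to the member at $t$. The isomorphism of polarized integral local systems descends to $B$. It respects the Hodge structures at one point, and hence everywhere. So $A'$ is isomorphic to the member at $t$ of the extended family. The extended families therefore cover all maps $B\to\cA_g$.
\end{proof}

By the Lefschetz theorem, one may take for $U$ a general linear curve section of $B$ in any projective embedding.

\subsection{The order of growth is optimal}

\begin{prop}\label{prop:sharp}
Let $n\ge1$, $q\ge0$ and $s\ge3$. There is a curve of type $(q,s)$ carrying at least $2^{2q+s-5}$ deformation types of non-isotrivial smooth families of canonically polarized $n$-folds with Hilbert polynomial $(2m-1)^n$. The same holds for principally polarized abelian varieties of any dimension $g\ge2$.
\end{prop}

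\begin{proof}
The smooth projective model $C$ of $v^{2q+1}=t(1-t)$ has genus $q$, and the function $t$ is totally ramified over $0$, $1$ and $\infty$. Let $U$ be the complement in $C$ of the three points above them and of $s-3$ further points.

The polynomial $x^5-5tx+4t$ has discriminant $4^4\,5^5\,t^4(1-t)$. So
\[
y^2=x^5-5tx+4t
\]
defines a smooth family of curves of genus $2$ over $U$. It is not isotrivial, because the fibre at $t=1$ is a stable curve with one node.

Let $\bV$ be the rank $4$ local system of first cohomology groups. Using the hyperelliptic involution, twist the family by a character $\chi:\pi_1(U)\to\{\pm1\}$. There are $2^{2q+s-1}$ such characters, and the twisted family has local system $\bV\otimes\chi$. If $\bV\otimes\chi\simeq\bV\otimes\chi'$, then $\chi\chi'$ occurs in $\End(\bV)$. For given $\chi$ this leaves at most $16$ possibilities for $\chi'$. Deformation equivalent families have isomorphic local systems, so we obtain at least $2^{2q+s-5}$ deformation types.

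For $n>1$, multiply the fibres by $n-1$ fixed curves of genus $2$. For abelian varieties, multiply the Jacobians by a fixed principally polarized factor. In both cases the local system changes only by a trivial summand, and the same count applies.
\end{proof}

\appendix
\section{Arakelov inequalities}\label{sec:arakelov}

The two statements below are known in substance; see \cite{BV,VZ,KL} for the first and \cite{fal,JL} for the second.

\begin{propA}\label{prop:arcan}
The stack $\cM_h$ satisfies an Arakelov inequality.
\end{propA}

\begin{proof}
Compactify the coarse moduli space inside the moduli space of stable varieties. For $\nu$ sufficiently large and divisible, the determinant of the direct image of the $\nu$-th pluricanonical sheaf descends to an ample $\mathbb Q$-line bundle $\lambda$ on this compactification \cite{kollar,fujino}. By Lemma~\ref{lem:compare}, it suffices to bound the degree of $\lambda$ on $C$. For an isotrivial family it is zero.

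Otherwise, let $\varphi:X\to C$ be an extension of the family with $X$ smooth and projective. Choose a finite cover $\pi:C'\to C$ over which the family has a semistable model $\varphi':X'\to C'$. The relative canonical model of $X'$ is the stable extension. So $\lambda$ pulls back to $\det\varphi'_*\omega^\nu_{X'/C'}$. By \cite[\S3]{weakpos}, the sheaf $\varphi'_*\omega^\nu_{X'/C'}$ is a subsheaf of full rank of $\pi^*\varphi_*\omega^\nu_{X/C}$. Hence
\[
\deg_C\lambda\le\deg\varphi_*\omega^\nu_{X/C}.
\]
By \cite{BV} and \cite[Theorem~0.3]{VZ}, the right-hand side is at most
\[
\bigl(n(2q-2+s)+s\bigr)\,\nu\,e\,h(\nu),
\]
where $n$ is the fibre dimension and $e$ depends only on $h$ and $\nu$.
\end{proof}

\begin{propA}\label{prop:arhodge}
A quasi-projective stack with a quasi-finite period map satisfies an Arakelov inequality.
\end{propA}

\begin{proof}
Let $\Theta$ be the Chern form, for the Hodge metric, of the Griffiths bundle $\Lambda=\bigotimes_p\det F^p$. We use three standard facts.
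\begin{enumerate}
\item $\Theta$ is semipositive, and it is positive in the directions in which the period map has non-zero derivative \cite{griffiths}.
\item Suppose that the boundary is a normal crossing divisor and the local monodromy is unipotent. Then the integrals of the powers of $\Theta$ compute the intersection numbers of the canonical extension of $\Lambda$ \cite[\S5]{CKS}. This extension commutes with pull-back to curves not contained in the boundary.
\item On a hyperbolic curve, $\Theta$ is at most a fixed multiple of the Poincar\'e area form. On any other curve it vanishes. This is the Schwarz lemma for period maps \cite[\S9]{GS}.
\end{enumerate}

Let $N^\circ\subset N$ be the inverse image of $\cM$. We claim that for every closed subset $N'\subset N$ there is a constant $m$ such that
\begin{equation}\label{eq:big}
\deg\gamma^*L\le m\int_{\gamma^{-1}(N^\circ)}\Theta
\end{equation}
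for every map $\gamma$ from a smooth projective curve to $N'$ whose image meets $N^\circ$. Under a finite cover of the curve, both sides are multiplied by the degree of the cover.

We argue by induction on $\dim N'$. We may assume that $N'$ is irreducible, has positive dimension and meets $N^\circ$. Choose a generically finite surjection $\tilde N\to N'$ from a smooth projective variety on which (2) applies. The period map on $\tilde N$ is generically an immersion. So $\Lambda$ is nef and big on $\tilde N$, by (1) and (2). Hence $\Lambda^m\otimes L^{-1}$ has a non-zero section for some $m$. Let $N''\subsetneq N'$ be the image of its divisor of zeros. If $\gamma$ does not map into $N''$, then after a finite cover it lifts to a curve in $\tilde N$ not contained in that divisor, and \eqref{eq:big} follows. The remaining curves are handled by the induction hypothesis.

Finally, any $f:U\to\cM$ lifts to $N$ after a finite cover. So \eqref{eq:big} gives $\deg f\le m\int_U\Theta$. By (3) and the Gauss--Bonnet formula, this is at most a constant multiple of $\max(0,2q-2+s)$.
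\end{proof}

\end{document}
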